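# Distributed function computation and multi-user capacity are uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** With one encoder and one decoder, the optimal rate for computing a function is conditional graph entropy, which can be calculated to any accuracy. We prove that with three encoders, or with three decoders, no algorithm approximates the optimal rate, even to within one bit. The same holds for the sum capacity of the three-user interference channel, the capacity region of the three-receiver broadcast channel with degraded message sets, and the Csiszár–Körner entropy characterization problem. All sources and channels are finite and memoryless. Hence none of these problems has a computable single-letter, or finite-letter, characterization. The main tool is an entropic rigidity theorem which forces arbitrary block codes to behave like permutations of coordinates.

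## 1. Introduction

### 1.1 The question and previous results

Orlitsky and Roche [OR] showed that conditional graph entropy is the optimal rate for computing a function with side information at the decoder. Harangi, Niu and Bai [HNB] gave an algorithm for it with a certified error bound. With several encoders [KM3, HK, DSME] no comparable general solution is known.

This is one case of a basic question of network information theory, emphasized by Csiszár and Körner [CK, Kö]: *do the rate regions of finite memoryless networks have computable characterizations?* The previous negative evidence is of three kinds.

* **Particular formulas fail.** Examples are the Han–Kobayashi region [NXY], superposition coding for three receivers with degraded message sets [NY], and recently Marton's region [HLL]. These results leave room for better formulas.
* **Certain exact questions are undecidable.** Examples are exact solvability of network coding and conditional independence implication (Li [L1], Kühne and Yashfe [KY]), and membership in the closed entropic cone (Yashfe [Y]). These results use an unbounded number of terminals or variables, and they do not exclude approximation to arbitrary accuracy.
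* **Channels with memory have uncomputable capacity** [EP].

Li [L2] characterizes general capacity regions by first-order formulas without cardinality bounds, but this gives no algorithm. To my knowledge, uncomputability of rates was not known for any class of finite memoryless networks.

### 1.2 Results

All alphabets are finite, all probabilities are rational, and all sources and channels are memoryless. Achievability means vanishing average block error probability. Logarithms are to base 2. We consider five quantities.

**(A) Three encoders, one decoder.** Encoder $j$ sees $S_j^n$. The decoder must recover $f(S_1,S_2,S_3)$ at all $n$ positions. The value is the least sum rate.

**(B) One encoder, three decoders.** The encoder sees $S^n$ and sends one message to all decoders. Decoder $j$ has side information $S_j^n$ and must recover $f_j(S,S_j)$ at all positions. The value is the least rate. With one decoder it is conditional graph entropy.

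**(C) Broadcast with degraded message sets.** All three receivers want a message of rate $R_0$. Receivers 1 and 2 also want a message of rate $R_1$. The value is the maximum of $\frac54R_0+R_1$ over the capacity region.

**(D) Interference.** The value is the sum capacity of a three-user interference channel.

**(E) Entropy characterization** [CK, Ch. 15]. Given the law of $(S,S_1,S_2,S_3)$, the value is the supremum, over $n$ and functions $M$ of $S^n$, of
$$\tfrac1n\left[\tfrac12H(S_1^n|M)+\tfrac12H(S_2^n|M)-H(S_3^n|M)\right].$$

**Theorem 1.** *For each of (A)–(E), an algorithm converts a Turing machine into an instance and a rational number $\theta$ with the following property.*

* *In (A) and (B), the value is at most $\theta$ if the machine halts, and at least $\theta+1$ otherwise.*
* *In (C), (D) and (E), the value is at least $\theta+1$ if the machine halts, and at most $\theta$ otherwise.*

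Grouping letters into blocks enlarges the gap. So for each of the five problems:

1. No algorithm approximates the value within any fixed additive error.
2. No optimization of entropy expressions gives the value, if its number of letters and its auxiliary alphabet sizes are computable from the instance. Such a formula could be evaluated by grid search.
3. No computable sequence of converse bounds converges to the value on every instance. Such a sequence would enumerate the non-halting machines.

Three is the least possible number of receivers in (C), and of entropy terms in (E), since Körner and Marton gave single-letter solutions for two [KM1, KM2]. I do not settle (A), (B) or (D) with "three" replaced by "two". The alphabets in Theorem 1 grow with the machine.

### 1.3 The core statement

A *linear erasure channel* has inputs $x,y\in\mathbb F_2^d$ and is specified by a finite list of linear forms in $(x,y)$. Its output $z$ shows each form independently with a prescribed rational probability, and otherwise erases it.

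For $n$ uses put $N=nd$, and write $X,Y\in\mathbb F_2^N$ for the inputs and $Z$ for the output. For a permutation $\pi$ of $[N]$, let $Y^\pi=(Y_{\pi(i)})_i$. Define $I_\pi$ to be $I(X,Y;Z)$ when $X$ is uniform and $X\oplus Y^\pi$ is a constant vector. The constant does not matter.

**Theorem 2.** *An algorithm converts a Turing machine into a linear erasure channel and a rational number $t$ such that:*

1. *If the machine halts, then $I_\pi\le nt$ for some $n$ and $\pi$.*
2. *Otherwise, for all $n$, all $\lambda\in[1,\frac54]$, and all $(M,X,Y)$ independent of the erasures,*
$$\tfrac12H(X|M)+\tfrac12H(Y|M)-\lambda I(X,Y;Z|M)\le n(d-\lambda t-2).\tag{1}$$

The source of undecidability is the theorem on finite permutation actions behind the disproof of the Aldous–Lyons conjecture [BCLV, BCV]. The difficulty is that a code need not have any algebraic structure. Section 2 shows that plain erasures force $Y$ to be a permuted and translated copy of $X$, with almost linear stability. Section 3 turns halting into a cycle-counting problem for permutations. Section 4 adds rarely shown parities which count those cycles, and Section 5 deduces Theorem 1.

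Besides [BCLV, BCV] and standard coding theorems [EK], we use only the Friedgut–Kalai–Naor theorem.

## 2. Rigidity

Let $h$ be the binary entropy function and let $\bar h(p)=h(\min(p,\frac12))$, which is nondecreasing and concave. A random set $D\subseteq[N]$ satisfies
$$H(D)\le N\bar h(\mathbb E|D|/N).\tag{2}$$

A *uniform set* is a uniformly random subset of $[N]$. Let $S$ be a uniform set independent of $V=(V_1,\dots,V_N)$ and $W$. The chain rule gives $H(V_S|S,W)=\frac12\sum_i\mathbb E_SH(V_i|V_{S\cap[i-1]},W)$. Hence
$$H(V_S|S,W)\ge\tfrac12H(V|W),\qquad H(V_S|S,W)\ge\mathbb E_S\sum_{i\notin S}H(V_i|V_S,W).\tag{3}$$

A *copy of $U$ over $W$* is a new variable drawn from the conditional law of $U$ given $W$, conditionally independent of all earlier variables given $W$. This device is due to Zhang and Yeung [ZY]. All constants in this section are absolute.

**Theorem 3 (rigidity).** *Let $0<\delta\le1$, and let $X,Y\in\mathbb F_2^N$ be random vectors with*
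$$H(X),H(Y)\ge(1-\delta)N,\qquad \mathbb E_{S,T}H(X_S,Y_T)\le(\tfrac34+\delta)N,$$
*where $S,T$ are independent uniform sets. Then there is a random permutation $\pi$, jointly distributed with $(X,Y)$, such that $c=X\oplus Y^\pi$ satisfies*
$$H(X|\pi,c)\ge N-C\delta\log^C(2/\delta)\,N.$$

It is essential later that the loss is $\delta^{1-o(1)}$.

### 2.1 Two independent observers split the coordinates

**Lemma 4.** *Suppose $X\in\{\pm1\}^N$ and $A,B$ satisfy*
$$H(X)\ge N-\Delta,\qquad I(A;B)\le\Delta,\qquad\sum_i\big[H(X_i|A)+H(X_i|B)\big]\le N+\Delta.$$
*Then there is a random set $D$ with*
$$H(D)+H(X_D|A,D)+H(X_{D^c}|B,D)=O\big(N\bar h(\Delta/N)\big).$$

*Proof.* We may assume $\Delta\le N$. Put $a=\mathbb E[X|A]$, $b=\mathbb E[X|B]$, and
$$\phi(t)=1-h\Big(\frac{1+t}2\Big)=\sum_{k\ge1}\frac{t^{2k}}{2k(2k-1)\ln2}.$$
Then $t^2/2\le\phi(t)\le t^2$, and by hypothesis
$$\mathbb E\sum_i[\phi(a_i)+\phi(b_i)]\ge N-\Delta.\tag{4}$$
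For any $X^*\in\{\pm1\}^N$ with $H(X^*)\ge N-\Delta$ and any $U$, subadditivity gives
$$\mathbb E\sum_i\phi(\mathbb E[X_i^*|U])\le N-H(X^*|U)\le\Delta+I(X^*;U).\tag{5}$$

*Each observer knows a typical bit either completely or not at all.* Obtain $\tilde X$ by flipping each coordinate of $X$ independently with probability $\frac14$. Then $H(\tilde X)\ge H(X)$, and
$$I(\tilde X;A)+I(\tilde X;B)\le I(\tilde X;A,B)+I(A;B)\le N\phi(\tfrac12)+\Delta.$$
Let $\psi(t)=\phi(t/2)-\phi(\frac12)\phi(t)$. Applying (5) to $\tilde X$ and using (4), we get
$$\mathbb E\sum_i[\psi(a_i)+\psi(b_i)]\le4\Delta.$$
Since $\frac1{16}<\phi(\frac12)<\frac14$, the coefficient $c_0$ of $t^2$ in $\psi$ is positive and all higher even coefficients are negative. Also $\psi(1)=0$. Therefore $\psi(t)\ge c_0t^2(1-t^2)$.

Let $\hat a_i=\operatorname{sgn}a_i$ if $|a_i|>\frac12$, and $\hat a_i=0$ otherwise. Put $\alpha_i=|\hat a_i|$, and define $\hat b_i,\beta_i$ likewise. We have $t^2=O(\psi(t))$ for $|t|\le\frac12$, and $1-|t|=O(\psi(t))$ for $|t|>\frac12$. Consequently
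$$\mathbb E\|a-\hat a\|^2=O(\Delta),\qquad\mathbb E\,\#\{i:\hat a_i=-X_i\}=O(\Delta),\tag{6}$$
and likewise for $b$. With (4), the same bounds give $\mathbb E\sum(\alpha_i+\beta_i)\ge N-O(\Delta)$. Writing $\Gamma=\mathbb E\sum\alpha_i\beta_i$, this says
$$\mathbb E\sum(1-\alpha_i)(1-\beta_i)\le\Gamma+O(\Delta).\tag{7}$$

*Few bits are known to both.* Let $A'$ and $X'$ be separate copies of $A$ and $X$ over $B$. Define $\alpha'$ from $A'$ as $\alpha$ was defined from $A$. Then $I(X';A,A')\le I(B;A,A')\le2\Delta$ and $\mathbb E[X'|A,A']=\mathbb E[b|A,A']$. By (5) and (6),
$$\mathbb E\big\|\mathbb E[\hat b|A,A']\big\|^2=O(\Delta).$$
Using a copy of $X$ over $A$ in the same way,
$$\mathbb E\big\|\mathbb E[\hat a|B,A']\big\|^2=\mathbb E\big\|\mathbb E[\hat a|B]\big\|^2=O(\Delta).$$
By (6), $\Gamma\le\mathbb E\sum\hat a_i\hat b_i+O(\Delta)$. Split $\hat a_i\hat b_i$ as $(1-\alpha_i')\hat a_i\hat b_i+\alpha_i'\hat b_i\hat a_i$. Condition the first term on $(A,A')$ and the second on $(B,A')$. Cauchy–Schwarz gives
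$$\Gamma\le O(\Delta)+O(\sqrt\Delta)\Big[\Big(\mathbb E\sum\alpha_i(1-\alpha_i')\Big)^{1/2}+\Big(\mathbb E\sum\alpha_i'\beta_i\Big)^{1/2}\Big].$$
The last expectation equals $\Gamma$. The other is at most $2\Gamma+O(\Delta)$, by (7) and the inequality $\alpha(1-\alpha')\le\alpha\beta+(1-\alpha')(1-\beta)$. Thus $\Gamma\le O(\Delta+\sqrt{\Delta\Gamma})$, so $\Gamma=O(\Delta)$.

Take $D=\{i:\alpha_i=1\}$. It is a function of $A$, and by (7) its expected distance from $\{i:\beta_i=0\}$ is $O(\Delta)$. So (2) gives the required bound on $H(D)\le I(A;B)+H(D|B)$. By (6) and (7), $\hat a$ predicts $X_D$ and $\hat b$ predicts $X_{D^c}$, each with $O(\Delta)$ expected errors or missing values. Applying (2) to the error sets finishes the proof. ∎

### 2.2 Proof of Theorem 3

Call a quantity *small* if it is at most $C\delta\log^C(2/\delta)N$ for an absolute constant $C$. If $\Delta$ is small, so is $N\bar h(\Delta/N)$. In particular, a random set of small expected size has small entropy.

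**Step 1: half of $Y$ determines a set of coordinates of $X$.** By (3), $\mathbb E_TH(Y_T)\ge(\frac12-\delta)N$. Hence
$$\mathbb E_{S,T}H(X_S|Y_T)\le(\tfrac14+2\delta)N.\tag{8}$$
Also $\mathbb E_TH(X|Y_T)\ge(\frac12-\delta)N$, so $\mathbb E_{S,T}I(X_S;X_{S^c}|Y_T)\le5\delta N$.

Fix $S$ and $T$. Let $A$ consist of $Y_T$, a copy of $X_S$ over $(X_{S^c},Y_T)$, and a copy of $X_{S^c}$ over $(X_S,Y_T)$. Define $B$ in the same way from $T^c$. The four copies are conditionally independent given $(X,Y)$. Therefore
$$I(A;X,Y|Y_T)\le2I(X_S;X_{S^c}|Y_T),$$
the analogous bound holds for $B$, and
$$I(A;B)\le I(Y_T;Y_{T^c})+I(A;X,Y|Y_T)+I(B;X,Y|Y_{T^c}).$$
Since $I(Y_T;Y_{T^c})\le\delta N$, all these quantities have average $O(\delta N)$ over $S,T$.

For $i\notin S$ we have $H(X_i|A)\le H(X_i|X_S,Y_T)$. For $i\in S$ the same holds with $S^c$. By (3) and (8), the average of $\sum_iH(X_i|A)$ is at most $(\frac12+4\delta)N$, and likewise for $B$. So
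$$\Delta_{S,T}=\sum_i[H(X_i|A)+H(X_i|B)]-N+2\delta N+2I(A;B)$$
has average $O(\delta N)$. Moreover $\Delta_{S,T}\ge\delta N+I(A;B)$, because $H(X|A)+H(X|B)\ge H(X)-I(A;B)$.

Apply Lemma 4 with $\Delta=\Delta_{S,T}$. The resulting set satisfies
$$H(X_D|Y_T,D)\le H(X_D|A,D)+I(A;X|Y_T)+H(D),$$
and similarly for $D^c$. Average using the concavity of $\bar h$, and then choose the best $S$ for each $T$. We obtain random sets $D_T$ such that
$$\mathbb E_T\big[H(D_T)+H(X_{D_T}|Y_T,D_T)+H(X_{D_T^c}|Y_{T^c},D_T)\big]\ \text{ is small.}\tag{9}$$
Realize all the $D_T$ on one probability space with $(X,Y)$.

**Step 2: $T\mapsto D_T$ is close to taking preimages.** Let $T_1,\dots,T_p$, with $p\le3$, be uniform sets. They may be coupled arbitrarily, but are jointly independent of $X$, $Y$ and the family $(D_T)$.

Describe $X$ by giving the sets $D_{T_j}$, then $Y$ on $\bigcup T_j$, then $X$ on $\bigcup D_{T_j}$, and then the rest of $X$. By (9),
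$$(1-\delta)N\le\mathbb E\Big|\bigcup T_j\Big|+N-\mathbb E\Big|\bigcup D_{T_j}\Big|+\text{small}.$$
This also holds after complementing any of the pairs $(T_j,D_{T_j})$. Thus every cell of the Venn diagram of the $D_{T_j}$ has expected size at least that of the corresponding cell for the $T_j$, up to a small error. Both families of cells partition $[N]$. Hence *corresponding cells have the same expected size, up to a small error.*

Put $f_i(T)=1$ if $i\in D_T$, and $f_i(T)=-1$ otherwise. Let $W_k(f_i)$ be the Fourier weight of this random Boolean function at level $k$. Taking $(T_1,T_2)$ to be $\rho$-correlated shows that $\mathbb E\sum_i\sum_k\rho^kW_k(f_i)$ differs from $\rho N$ by a small amount. Subtracting the case $\rho=-\frac12$ from $\rho=\frac12$ gives
$$N-\text{small}\le\mathbb E\sum_i\sum_{k\text{ odd}}2^{1-k}W_k(f_i)\le N-\tfrac34\,\mathbb E\sum_i(1-W_1(f_i)).$$

The Friedgut–Kalai–Naor theorem [FKN; OD, §2.5] says that a Boolean function $f$ differs from a coordinate function, or from the negation of one, on a fraction $O(1-W_1(f))$ of inputs. Let $\sigma(i)$ be the coordinate assigned to $f_i$ and let $\epsilon_i$ be that fraction. Then $\mathbb E\sum\epsilon_i$ is small.

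To exclude negations, take independent $T_1,T_2$ and put $T_3=T_1\triangle T_2$. These three sets have empty intersection, so $\mathbb E|D_{T_1}\cap D_{T_2}\cap D_{T_3}|$ is small. An index $i$ with a negated coordinate lies in this intersection with probability at least $\frac14-3\epsilon_i$. So the expected number of such indices is small.

We now have a random map $\sigma:[N]\to[N]$ with $\mathbb E|D_T\triangle\sigma^{-1}(T)|$ small. By (2) and (9), for any uniform set $T$ independent of $(X,Y,\sigma)$, the set $F=\sigma^{-1}(T)$ satisfies
$$H(F|T)\ \text{ and }\ H(F,X_F|T,Y_T)\ \text{ are small.}\tag{10}$$

**Step 3: replacing $\sigma$ by a permutation almost independent of $(X,Y)$.** Let $\sigma'$ be a copy of $\sigma$ over $(T,F)$. Then
$$I(\sigma';X,Y,\sigma,T)=I(\sigma;T,F)=H(F|T),\tag{11}$$
which is small. In particular $H(T|\sigma,\sigma')\ge N-H(F|T)$.

Consider the graph on $[N]$ with edges $\{\sigma(i),\sigma'(i)\}$. Let $K$ be the union of its components with at least two vertices. Since $\sigma^{-1}(T)=\sigma'^{-1}(T)$, the set $T$ is a union of components, and there are at most $N-|K|/2$ components. Therefore $\mathbb E|K|\le2H(F|T)$ is small.

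Let $R$ be the image of $\sigma$. It differs from the image of $\sigma'$ only inside $K$. By (2) and (11), $H(R)\le I(\sigma;\sigma')+H(R|\sigma')$ is small.

Take a fresh uniform set $T_1$ and put $T_2=T_1\triangle R$. Each of these is uniform and independent of $(X,Y,\sigma)$, and their preimages under $\sigma$ partition $[N]$. Using (10) twice,
$$(1-\delta)N\le H(R)+\mathbb E|T_1\cup T_2|+\text{small}\le N-\tfrac12\mathbb E(N-|R|)+\text{small}.$$
So $\mathbb E(N-|R|)$ is small.

The maps $\sigma$ and $\sigma'$ differ only on $\sigma^{-1}(K)$, which has size at most $|K|+N-|R|$. Change $\sigma'$ into a permutation $\pi$, by a fixed rule, using as few changes as possible. Since $\sigma'$ has the law of $\sigma$, the expected number of changes is $\mathbb E(N-|R|)$. Thus $\pi$ differs from $\sigma$ in a small expected number of places. By (10) and (11), for a fresh uniform set $T$,
$$I(\pi;X,Y)\ \text{ and }\ H(X_{\pi^{-1}(T)}|T,Y_T,\pi)\ \text{ are small.}\tag{12}$$

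**Step 4: the offset has small entropy.** Put $V_i=(X_i,Y_{\pi(i)})$ and $S=\pi^{-1}(T)$. Then $S$ is uniform and independent of $(X,Y,\pi)$. By (12), $H(V_S|S,\pi)\le N/2+\text{small}$.

Let $W=(\pi,S,V_S)$, and let $H_w,I_w$ refer to the conditional law given $W=w$. By (3),
$$\mathbb E_w\sum_{i\notin S}H_w(V_i)\le N/2+\text{small}.$$
On the other hand,
$$\mathbb E_w\sum_{i\notin S}H_w(X_i)\ge H(X|W)\ge H(X|\pi)-H(V_S|S,\pi)\ge N/2-\text{small},$$
and likewise for $Y^\pi$. Hence $\mathbb E_w\sum_{i\notin S}\big(1-I_w(X_i;Y_{\pi(i)})\big)$ is small.

For two bits $x,y$ with $1-I(x;y)=u$, the bit $x\oplus y$ differs from some constant with probability at most $2u$. This is trivial for $u\ge\frac14$. For $u<\frac14$, the best predictor of $x$ from $y$ errs with probability at most $H(x|y)/2\le u/2$. It is not constant, since $H(x)>\frac34>h(\frac18)$, so it is $y$ or $y\oplus1$.

Thus $W$ predicts $c_{S^c}$ with a small expected number of errors, and $H(c_{S^c}|W)$ is small. Also
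$$I(c_{S^c};V_S|S,\pi)\le I(V_{S^c};V_S|S,\pi)=2H(V_S|S,\pi)-H(V|\pi)$$
is small. By (3), $H(c|\pi)\le2H(c_{S^c}|S,\pi)$ is therefore small. Finally,
$$H(X|\pi,c)\ge H(X)-I(X;\pi)-H(c|\pi)\ge N-\text{small}.\qquad∎$$

## 3. From Turing machines to cycles in graph covers

We use the following theorem of Bowen, Chapman, Lubotzky and Vidick, and of Bowen, Chapman and Vidick.

**Theorem 5** ([BCLV, Theorems 7.3, 7.4 and the proof of Corollary 7.5], [BCV]). *From a Turing machine one can compute a finite set $\mathcal W$ of words in a finitely generated free group, a family $\mathcal A$ of subsets of $\mathcal W$, and a rational $\gamma\in(0,1)$ with the following property. In an action of the group on a nonempty finite set, call a point $\omega$ good if its pattern $\{w\in\mathcal W:w\omega=\omega\}$ belongs to $\mathcal A$.*

* *If the machine halts, then in some finite action every point is good.*
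* *Otherwise, in every finite action at least a fraction $\gamma$ of the points are not good.*

The cited statement uses a probability distribution on finitely many tests of the stabilizer of a point. The form above follows by requiring all tests of positive probability to pass.

### 3.1 Counting fixed points

Let $\Omega_n=[n]\times\mathbb Z_m$ and $J(i,j)=(i,j+1)$. Write $\operatorname{fix}(g)$ for the fraction of points fixed by $g$. Given a finite list of words in unknown permutations and the constant $J$, let $\Phi(n)$ be the maximum of $\sum_w\operatorname{fix}(w)$ over all assignments of permutations of $\Omega_n$ to the unknowns.

**Lemma 6.** *From the machine one can compute $m$, a list of words and an integer $v$ such that $\Phi(n)\ge v-\gamma/2$ for some $n$ if the machine halts, and $\Phi(n)\le v-\gamma$ for all $n$ otherwise.*

*Proof.* To the generators in Theorem 5 add an unknown $r_P$ for each $P\in\mathcal A$. Form the lists
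$$U_0=(r_P)_{P\in\mathcal A},\qquad U_w=\big(w,(r_P)_{P\ni w}\big)\quad(w\in\mathcal W).$$
For each list $U$, let $p_U$ be the product of its entries, and add an unknown $\tau_U$. Take $m\ge8(|\mathcal W|+1)/\gamma$ and $v=\sum_U(|U|+1)$. The objective is
$$\sum_U\Big[\sum_{u\in U}\operatorname{fix}(u)+2\sum_{j=1}^{m-1}\operatorname{fix}(J^{-j}\tau_U^{-1}p_U\tau_U)\Big].$$

Let $\nu_U(\omega)$ count the entries of $U$ that move $\omega$. The sum over $j$ is at most $1-\operatorname{fix}(p_U)\le\mathbb E_\omega\min(\nu_U,1)$. So the bracket is at most $|U|+1-\mathbb E_\omega|\nu_U-1|$. If $\nu_U(\omega)=1$ for all $U$, then exactly one $r_P$ moves $\omega$, and the pattern of $\omega$ is that $P$. This proves the non-halting bound.

If the machine halts, take an action on $[n]$ with all points good, and extend it trivially to the second coordinate of $\Omega_n$. Let $r_P$ act as $J$ on points of pattern $P$ and trivially elsewhere. In each list the supports partition $\Omega_n$. So $\sum_{u\in U}\operatorname{fix}(u)=|U|-1$, and $p_U$ has no fixed points.

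Write out the cycles of $p_U$ one after another, each in cyclic order, and cut the sequence into $n$ blocks of length $m$. Let $\tau_U$ map $\{i\}\times\mathbb Z_m$ onto block $i$. A point leaves its block under $p_U$ only if it is last in a block or last in a cycle that was cut. There are at most $2n$ such points. So each bracket is at least $|U|+1-4/m$. ∎

### 3.2 Counting cycles

Let $G$ be a simple graph with oriented edges, each declared *wired* or *free*. A wired edge $e$ carries a prescribed power $g_e$ of $J$. Assigning arbitrary permutations $g_e$ of $\Omega_n$ to the free edges defines a cover $\Lambda$ of $G$. Its vertex set is $V(G)\times\Omega_n$, and over $e=(a,b)$ it has the edges joining $(a,\omega)$ to $(b,g_e\omega)$.

**Lemma 7.** *From the words one can compute such a graph $G$, of girth $\ell\ge6$, whose free edges form a matching, with the following property. For every $n$, the maximum number of $\ell$-cycles in $\Lambda$ is $|\Omega_n|(v_0+\Phi(n))$, where $v_0$ is the total number of occurrences of unknowns in the words.*

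*Proof.* Choose an even $\ell\ge6$ which is at least four times the length of every word. Build $G$ from three kinds of pieces.

* For each word take an $\ell$-cycle spelling it. An occurrence of an unknown is a free edge, oriented backwards for an inverse. A power of $J$ is a wired edge. Pad with wired identity edges so that distinct free edges are at distance at least 3.
* For each unknown take a separate free *master edge*.
* Join each occurrence to its master edge, tail to tail and head to head, by two new paths of $\ell/2-1$ wired identity edges.

Any cycle of $G$ uses an even number of joining paths. With none, it is a word cycle. With at least four, its length is at least $2\ell-4>\ell$. With two, it has length $\ell$ if it consists of an occurrence, its master edge and their two paths, and it is longer otherwise. So $G$ has girth $\ell$, with one $\ell$-cycle for each word and one for each occurrence.

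Every $\ell$-cycle of $\Lambda$ lies over one of these. The number over a word cycle is the number of fixed points of the word, evaluated using the permutations on its own edges. The number over an occurrence cycle is the number of points where the occurrence agrees with its master.

If an occurrence differs from its master at $j$ points, replacing it by the master gains $j$ cycles of the second kind and loses at most $j$ of the first. So the maximum is attained when all occurrences equal their masters. ∎

## 4. Proof of Theorem 2

Number the vertices of $G$ as $1,\dots,k$ and put $d=km$. Index the bits of $x$ and of $y$ by $[k]\times\mathbb Z_m$. The $N=nd$ coordinates of a block are then indexed by $[k]\times\Omega_n$. Call $a$ the *type* of coordinate $(a,\omega)$.

For a small rational $\eta>0$, the channel has three groups of forms.

1. Each bit of $x$ and of $y$ is shown with probability $\frac12$.
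2. Each bit of type $a$, in $x$ and in $y$, is listed again and shown with probability $a\eta$.
3. The following parities are shown with probability $\eta^3$ each, for all $j\in\mathbb Z_m$: the form $x_{a,j}\oplus x_{b,j+p}$ for a wired edge $(a,b)$ carrying $J^p$, and the form $y_{a,j}\oplus y_{b,j}$ for a free edge $(a,b)$.

In this section, implied constants and thresholds for "sufficiently small $\eta$" are computable from $G$. They do not depend on $n$.

### 4.1 Permutations are optimal to every order in $\eta$

**Lemma 8.** *For every $n$, every law of $(X,Y)$ and every $\lambda\in[1,\frac54]$,*
$$\tfrac12H(X)+\tfrac12H(Y)-\lambda I(X,Y;Z)\le N-\lambda\min_\pi I_\pi+O(\eta^{3\ell+1})N.$$

*Proof.* Write $Z=(Z_0,Z_1)$, where $Z_0$ is the output of group 1. Put $\bar H=\frac12(H(X)+H(Y))$ and $I_0=I(X,Y;Z_0)=\mathbb E_{S,T}H(X_S,Y_T)$. By (3),
$$I_0\ge\tfrac12\mathbb E_T\big[H(Y_T)+H(X,Y_T)\big]\ge\tfrac14H(Y)+\tfrac12H(X).$$
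Averaging with the symmetric bound gives $I_0\ge\frac34\bar H$. Define
$$\delta N=\max\{N-H(X),\ N-H(Y),\ I_0-\tfrac34N\}.$$
Then $\delta\le1$, and by continuity we may assume $\delta>0$. Also $\delta N\le2(N-\bar H)+(I_0-\frac34\bar H)$. Since $1-\frac34\lambda\ge\frac1{16}$,
$$\bar H-\lambda I_0=(1-\tfrac34\lambda)\bar H-\lambda(I_0-\tfrac34\bar H)\le(1-\tfrac34\lambda)N-\delta N/32.\tag{13}$$

Take $(\pi,c)$ from Theorem 3, with $(X,Y,\pi,c)$ independent of the erasure pattern $\xi$. Then
$$I(X,Y;Z_1|Z_0)=H(Z_1|Z_0,\xi)\ge H(Z_1|Z_0,\xi,\pi,c).$$
Condition on values of $\pi$ and $c$, and let $\Delta=N-H(X)$ under this conditional law. Every form is now an affine function of $X$.

Fix $\xi$ as well. Then $Z_0$ is equivalent to $X_R$ for a set $R$ of coordinates. Let $Q$ be the set of coordinates involved in the forms shown in $Z_1$. Let $r$ be the rank of those forms modulo the coordinates in $R$. Given $X_R$ and $Z_1$, the vector $X_{Q\setminus R}$ has at most $2^{|Q\setminus R|-r}$ possible values. So
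$$H(Z_1|X_R)\ge H(X_{Q\setminus R}|X_R)-|Q\setminus R|+r\ge r-\sum_{i\in Q\setminus R}\big(1-H(X_i|X_R,X_{<i})\big).$$
The summands are nonnegative, and their sum over all $i\notin R$ is $N-|R|-H(X|X_R)\le\Delta$.

Now average over $\xi$. The set $Q$ is independent of $R$ and contains each coordinate with probability at most $4k\eta$. Also $\mathbb Er=I_\pi-\mathbb E|R|=I_\pi-\frac34N$. So the average is at least $I_\pi-\frac34N-4k\eta\Delta$. Averaging over $(\pi,c)$ and using Theorem 3,
$$I(X,Y;Z_1|Z_0)\ge\min_\pi I_\pi-\tfrac34N-4k\eta\,C\delta\log^C(2/\delta)N.$$

Together with (13), this proves the lemma with error term
$$\delta N\big(5Ck\eta\log^C(2/\delta)-\tfrac1{32}\big).$$
This is positive only when $\log(2/\delta)>(160Ck\eta)^{-1/C}$. Its supremum over $\delta$ is therefore $O(\eta^p)N$ for every fixed $p$. ∎

### 4.2 The best permutation counts cycles

Put $\kappa=(\ell+1)4^{-\ell}-\ell\,4^{-\ell-1}>0$.

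**Lemma 9.** *There is a computable rational polynomial $P$ such that, for sufficiently small $\eta$ and all $n$,*
$$N-\min_\pi I_\pi=|\Omega_n|\Big[P(\eta)+\kappa\eta^{3\ell}\big(v_0+\Phi(n)\big)+O(\eta^{3\ell+1})\Big].$$

*Proof.* Let $X$ be uniform and $Y^\pi=X$. Call coordinate $i$ *hidden* if groups 1 and 2 show neither $X_i$ nor $Y_{\pi(i)}$. Write $a(i)$ for the type of $i$, and put $e_a=(1-a\eta)/2$. Then
$$N-I_\pi=H(X|Z)=\sum_ie_{a(i)}e_{a(\pi(i))}-\mathbb Er',\tag{14}$$
where $r'$ is the rank of the shown parities restricted to the hidden coordinates.

*The best $\pi$ preserves types.* Suppose $j>0$ coordinates have partners of a different type. Rematch them among the same partners so that types agree. The sum in (14) increases by
$$\tfrac12\sum_i\big(e_{a(i)}-e_{a(\pi(i))}\big)^2\ge j\eta^2/8.$$
At most $2jk$ parities involve the affected bits, and without them the rank is the same before and after. So $\mathbb Er'$ changes by at most $2jk\eta^3$. For $\eta<1/(16k)$ the rematching is an improvement.

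A type-preserving $\pi$ is a tuple $(\pi_a)$ of permutations of $\Omega_n$. Expressed in terms of $X$, the parities are exactly the edges of a cover $\Lambda$, with $g_e=\pi_b^{-1}\pi_a$ on a free edge $e=(a,b)$. The free edges form a matching, so every assignment of the $g_e$ occurs.

*A percolation expansion.* Each edge of $\Lambda$ is shown with probability $\epsilon=\eta^3$. Each vertex $i$ is hidden with probability $q_i=e_{a(i)}^2$. These events are independent. The entropy $H(X|Z)$ is the expected number of components of the shown subgraph that are entirely hidden.

For $F\subseteq E(\Lambda)$ define
$$\Psi(F)=\sum_{\text{components }K\text{ of }(V(\Lambda),F)}\ \prod_{i\in K}q_i,\qquad\mu(F)=\sum_{F'\subseteq F}(-1)^{|F\setminus F'|}\Psi(F').$$
Möbius inversion gives $H(X|Z)=\sum_F\epsilon^{|F|}\mu(F)$.

For nonempty $F$, the number $\mu(F)$ depends only on the graph formed by $F$ and its vertex types. It vanishes if that graph is disconnected, because $\Psi$ is then additive over the parts. Adding an edge changes $\Psi$ by at most 1, so $|\mu(F)|\le2^{|F|}$. A connected set of $j$ edges is traced by a walk of length $2j$, so there are at most $Nk^{2j}$ such sets. The terms with $|F|>\ell$ therefore contribute $O(\epsilon^{\ell+1})|\Omega_n|$.

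A connected $F$ with at most $\ell$ edges is a tree or an $\ell$-cycle. To count the trees, consider abstract trees with at most $\ell$ edges, equipped with a locally injective homomorphism to $G$. Such an object has no nontrivial automorphism, and it has exactly $|\Omega_n|$ lifts to $\Lambda$. The subtrees of $\Lambda$ correspond to the injective lifts.

By the girth condition, a lift fails to be injective only when it is a path of length $\ell$ going once around an $\ell$-cycle of $\Lambda$. Each $\ell$-cycle accounts for $\ell$ such paths, one for each vertex at which it can be cut open. Hence
$$H(X|Z)=|\Omega_n|P(\eta)+\epsilon^\ell\sum_{\ell\text{-cycles }F}\Big[\mu(F)-\sum_{i\in V(F)}\mu(F\text{ cut open at }i)\Big]+O(\epsilon^{\ell+1})|\Omega_n|.$$
Here $P$ collects the contributions of the empty set and of the finitely many abstract trees. It does not depend on $n$ or $\pi$.

It remains to evaluate the bracket. Give the edges separate probabilities $t_e$. Then $\mu(F)$ is the coefficient of $\prod_{e\in F}t_e$ in $\mathbb E\Psi$, so only components touching every edge of $F$ contribute. If all vertex weights equal $q$, this gives
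$$\mu(\ell\text{-cycle})=(1-\ell)q^\ell+\ell q^{\ell-1},\qquad\mu(\text{path with }\ell\text{ edges})=q^{\ell-1}(1-q)^2.$$
The bracket is then $(\ell+1)q^\ell-\ell q^{\ell+1}$. Our weights are $\frac14+O(\eta)$, so each bracket is $\kappa+O(\eta)$. There are $O(|\Omega_n|)$ cycles of length $\ell$. Maximizing over covers with Lemma 7 completes the proof. ∎

### 4.3 Conclusion

Put
$$t=d-m\big[P(\eta)+\kappa\eta^{3\ell}(v_0+v-\tfrac23\gamma)\big],\qquad\zeta=m\kappa\gamma\eta^{3\ell}/12.$$
By Lemmas 6 and 9, for a computable sufficiently small rational $\eta$:

* if the machine halts, then $\min_\pi I_\pi\le nt$ for some $n$;
* otherwise, $\min_\pi I_\pi\ge n(t+2\zeta)$ for all $n$.

Choose $\eta$ so that, in addition, the error term in Lemma 8 is at most $n\zeta$. In the non-halting case apply that lemma conditionally on each value of $M$. This gives (1) with $\zeta$ in place of 2.

Finally, treat $\lceil2/\zeta\rceil$ uses of the channel as one use. This multiplies $d$, $t$ and $\zeta$ by that integer. In the halting case use that many disjoint copies of $\pi$. Theorem 2 follows. ∎

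## 5. Proof of Theorem 1

Take the channel from Theorem 2. Let $L$ be its number of forms, $s$ the entropy of the erasure pattern in one use, and $u$ the expected rank of the forms shown in one use. For every input law, $I(X,Y;Z)\le nu$.

*In the halting case* fix $n$ and $\pi$ with $I_\pi\le nt$. For independent uniform $X,Y$, the vector $c=X\oplus Y^\pi$ is uniform, independent of $X$, and independent of $Y$. Moreover
$$H(Z|c)=I_\pi+ns,\qquad I(c;Z)=nu-I_\pi\le N.\tag{15}$$
We apply standard coding theorems to blocks of $n$ letters.

*In the non-halting case*, (1) with $\lambda=1$ has the following consequence. If $(M,X,Y)$ is independent of the erasures and $H(X|Y,M)+H(Y|X,M)=o(n)$, then
$$H(X,Y|M,Z)=H(X,Y|M)-I(X,Y;Z|M)\le n(d-t-2)+o(n).\tag{16}$$

In each problem we obtain a gap of 2 between computable real numbers, from which a rational $\theta$ can be computed.

### (A) Three encoders

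Let $x,y,x',y'$ be independent and uniform in $\mathbb F_2^d$, and let $z$ be the channel output for $(x,y)$. Set
$$S_1=(x,y'),\quad S_2=(x',y),\quad S_3=(x,y,z),\qquad f=(x\oplus x',\ y\oplus y',\ z).$$

*Halting.* The encoders form $X\oplus Y'^\pi$, $X'\oplus Y^\pi$ and $(c,Z)$ respectively. Together these are equivalent to $(X\oplus X',Y\oplus Y',c,Z)$, which has entropy $3N+I_\pi+ns$. Slepian–Wolf coding shows that the value is at most $3d+s+t$.

*Non-halting.* Let $M_1,M_2,M_3$ be the messages of a code with vanishing error. From $(M_1,X,Y,X',Z)$ one can run the decoder and recover $Y'$. Given $X$, the triple $(Y,X',Z)$ is independent of $(Y',M_1)$. So Fano's inequality gives $H(Y'|X,M_1)=o(n)$. Symmetrically, $H(X'|Y,M_2)=o(n)$.

Hence (16) applies to $M=(M_1,M_2,X\oplus X',Y\oplus Y')$. By Fano's inequality again,
$$H(M_1,M_2,M_3)\ge H(M,Z)-o(n)=4N+ns-H(X,Y|M,Z)-o(n).$$
The value is at least $3d+s+t+2$.

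### (B) Three decoders

The encoder sees independent uniform $x,y,w\in\mathbb F_2^d$. Decoder 1 knows $(x,w)$ and wants $y$. Decoder 2 knows $(y,w)$ and wants $x$. Decoder 3 knows $z$ and wants $w$.

*Halting.* Send $(c,W)$ to all three decoders by random binning. The rate needed is the largest of the three conditional entropies, which is $H(c,W|Z)=2N-nu+I_\pi$ per block. The value is at most $2d-u+t$.

*Non-halting.* Let $M_0$ be the message and put $M=(M_0,W)$. Decoders 1 and 2 show that (16) applies. Decoder 3 gives
$$H(M_0)\ge H(M|Z)-o(n)=3N-nu-H(X,Y|M,Z)-o(n).$$
The value is at least $2d-u+t+2$.

### (C) Broadcast

The input is $(x,y,w)$ with $w\in\mathbb F_2^{5d}$. The three outputs are $(x,w)$, $(y,w)$ and $(z,\tilde w)$, where $\tilde w$ shows each bit of $w$ independently with probability $\frac45$.

*Halting.* Use superposition coding with uniform input and cloud variable $(c,W)$. Its constraints are
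$$nR_0\le I(c;Z)+4N,\qquad nR_1\le N,\qquad n(R_0+R_1)\le6N.$$
By (15) the third is redundant. The value is at least $\frac54(u-t)+6d$.

*Non-halting.* Let $M_0$ be the common message and put $M=(M_0,W)$. The chain rule argument for (3) gives $I(W;\tilde W|M_0)\ge\frac45H(W|M_0)$. By Fano's inequality, up to $o(n)$,
$$\begin{aligned}
nR_0&\le I(X,Y,W;Z,\tilde W)-I(X,Y,W;Z,\tilde W|M_0)\\
&\le nu+4N-\tfrac45H(W|M_0)-I(X,Y;Z|M),\\
nR_1&\le H(W|M_0)+\tfrac12H(X|M)+\tfrac12H(Y|M).
\end{aligned}$$
By (1) with $\lambda=\frac54$, the value is at most $\frac54(u-t)+6d-2$.

### (D) Interference

The three senders input $(x,y)$, $w\in\mathbb F_2^d$ and $w'\in\mathbb F_2^L$ respectively. Receiver 1 sees $x$. Receiver 2 sees $(y,w\oplus x)$. Receiver 3 sees the erasure pattern and $w'\oplus z^\circ$, where $z^\circ$ is $z$ with erasures replaced by zeros.

For independent input blocks, the three sender–receiver mutual informations are at most
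$$H(X),\qquad N-H(X|Y),\qquad nL-I(X,Y;Z).$$
Equality holds when $W$ and $W'$ are uniform.

*Halting.* Take $X$ uniform and $Y^\pi=X$, and treat interference as noise. The value is at least $2d+L-t$.

*Non-halting.* The three bounds sum to $N+nL+I(X;Y)-I(X,Y;Z)$. Since $I(X;Y)\le\frac12H(X)+\frac12H(Y)$, Fano's inequality and (1) show that the value is at most $2d+L-t-2$.

### (E) Entropy characterization

Take $S=(x,y)$ uniform and $(S_1,S_2,S_3)=(x,y,z)$. For every function $M$ of $S^n$ we have $H(Z|M)=I(X,Y;Z|M)+ns$. If the machine halts, $M=c$ shows that the value is at least $d-t-s$. Otherwise (1) shows that it is at most $d-t-s-2$.

This proves Theorem 1. ∎

## References

[BCLV] L. Bowen, M. Chapman, A. Lubotzky, T. Vidick, *The Aldous–Lyons Conjecture I: Subgroup Tests*, arXiv:2408.00110.

[BCV] L. Bowen, M. Chapman, T. Vidick, *The Aldous–Lyons Conjecture II: Undecidability*, arXiv:2501.00173.

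[CK] I. Csiszár, J. Körner, *Information Theory: Coding Theorems for Discrete Memoryless Systems*, 2nd ed., Cambridge, 2011.

[DSME] V. Doshi, D. Shah, M. Médard, M. Effros, Functional compression through graph coloring, *IEEE Trans. Inf. Theory* 56 (2010).

[EK] A. El Gamal, Y.-H. Kim, *Network Information Theory*, Cambridge, 2011.

[EP] D. Elkouss, D. Pérez-García, Memory effects can make the transmission capability of a communication channel uncomputable, *Nature Commun.* 9 (2018).

[FKN] E. Friedgut, G. Kalai, A. Naor, Boolean functions whose Fourier transform is concentrated on the first two levels, *Adv. Appl. Math.* 29 (2002).

[HK] T. S. Han, K. Kobayashi, A dichotomy of functions F(X,Y) of correlated sources (X,Y) from the viewpoint of the achievable rate region, *IEEE Trans. Inf. Theory* 33 (1987).

[HLL] M. Huang, Y. Liu, Y. Liu, *Sub-optimality of Marton's inner bound for the two-receiver broadcast channel*, arXiv:2608.19869.

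[HNB] V. Harangi, X. Niu, B. Bai, *Conditional graph entropy as an alternating minimization problem*, arXiv:2209.00283.

[KM1] J. Körner, K. Marton, General broadcast channels with degraded message sets, *IEEE Trans. Inf. Theory* 23 (1977).

[KM2] J. Körner, K. Marton, Images of a set via two channels and their role in multi-user communication, *IEEE Trans. Inf. Theory* 23 (1977).

[KM3] J. Körner, K. Marton, How to encode the modulo-two sum of binary sources, *IEEE Trans. Inf. Theory* 25 (1979).

[Kö] J. Körner, The concept of single-letterization in information theory, in *Open Problems in Communication and Computation*, Springer, 1987.

[KY] L. Kühne, G. Yashfe, *On entropic and almost multilinear representability of matroids*, arXiv:2206.03465.

[L1] C. T. Li, Undecidability of network coding, conditional information inequalities, and conditional independence implication, *IEEE Trans. Inf. Theory* 69 (2023).

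[L2] C. T. Li, *First-order theory of probabilistic independence and single-letter characterizations of capacity regions*, arXiv:2108.07324.

[NXY] C. Nair, L. Xia, M. Yazdanpanah, Sub-optimality of Han–Kobayashi achievable region for interference channels, *Proc. ISIT*, 2015.

[NY] C. Nair, M. Yazdanpanah, Sub-optimality of superposition coding region for three receiver broadcast channel with two degraded message sets, *Proc. ISIT*, 2017.

[OD] R. O'Donnell, *Analysis of Boolean Functions*, Cambridge, 2014.

[OR] A. Orlitsky, J. R. Roche, Coding for computing, *IEEE Trans. Inf. Theory* 47 (2001).

[Y] G. Yashfe, *On the recognition problem for limits of entropy functions*, arXiv:2509.06302.

[ZY] Z. Zhang, R. W. Yeung, On characterization of entropy function via information inequalities, *IEEE Trans. Inf. Theory* 44 (1998).
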